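# Hydrodynamic Limit and Anomalous Diffusion for Interacting Generalized Langevin Equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Generalized Langevin Equation (GLE) with power-law memory describes one particle subdiffusing in a viscoelastic fluid. We study many such particles, at positive density and with short-range interactions, driven out of equilibrium by an external potential. In every dimension we prove a hydrodynamic limit and identify the limiting motion of a tagged particle. The macroscopic law is a fractional Langevin equation whose potential contains the excess chemical potential of its own density. The interaction enters only through the equilibrium equation of state. In particular, crowding changes neither the exponent nor the prefactor of the equilibrium Mean-Squared Displacement (MSD). The limit theorem holds as long as the macroscopic equation has a regular solution. We construct one for short times, near equilibrium, and for arbitrary forcing and time horizon at low density.

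## 1. Introduction

A microparticle in a viscoelastic fluid feels a drag that depends on its whole past, and the GLE is the usual model of its motion. For one free particle, McKinley and Nguyen [17] proved the "Meta-Theorem" that a memory kernel with tail $t^{-\alpha}$, $\alpha\in(0,1)$, gives an MSD of order $t^\alpha$. Stationary solutions in a confining potential are studied in [5, 9].

The fluids in which subdiffusion is observed are often crowded [10], and the particles in a suspension collide. We therefore consider $N$ particles on a torus of side $L$, with $N/L^d\to\varrho>0$, obeying the massless GLE

$$
\lambda\,dq_i=-\Big(\int_0^tK(t-s)\,dq_i(s)+\nabla_{q_i}H(q)+\tfrac1L\nabla U_{t/\theta_L}(q_i/L)\Big)dt+F_i(t)\,dt+\sqrt{2\lambda}\,dW_i. \tag{1.1}
$$

Here $q_i\in\mathbb R^d$ is read modulo $L$, $H$ is an interaction energy of range one, $U$ is an external potential on the unit torus $\mathbb T^d$, and $\theta_L$ is a time scale. The coordinates of the $W_i$ are standard Brownian motions, and those of the $F_i$ are centered stationary Gaussian noises with covariance $K(|t-s|)$. All of them are independent.

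Two questions arise. Which equation governs the density? Does the Meta-Theorem survive the collisions? We show that on large scales each particle follows

$$
\begin{gathered}
X(t)=X(0)-\frac1{\Gamma(\alpha)}\int_0^t(t-s)^{\alpha-1}\nabla\Phi_s(X(s))\,ds+B(t),\\
\Phi_t=U_t+\mu(\rho_t),\qquad X(t)\bmod 1\ \text{ has density }\rho_t/\varrho .
\end{gathered}\tag{1.2}
$$

In this equation $\mu$ is the excess chemical potential of $H$, and $B$ is a fractional Brownian motion with variance $2t^\alpha/\Gamma(1+\alpha)$ per coordinate.

Without memory ($K=0$), the density obeys a nonlinear diffusion equation. This was derived by Varadhan [23] in one dimension and by Buttà and Lebowitz [1] in higher dimensions. The tagged particle then involves a self-diffusion coefficient, which is a dynamical quantity [7, 18]. With memory or fractional noise, the many-particle limits known to us are of mean-field type [3, 4, 15, 19]: each pair interacts weakly, so no local equilibrium has to be established. For a single particle, the simulations of Goychuk [6] suggest that periodic and random potentials leave subdiffusion asymptotically unchanged. We know of no earlier hydrodynamic limit for (1.1).

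The main difficulty is that each particle carries its own history. The system behaves like a mixture of infinitely many species, and the force on one particle, of macroscopic size $L$, cannot be cancelled against the forces on its neighbors. We use Yau's relative entropy method [25], together with three observations.

1. The response of a particle splits into relaxation modes, and the modes of rate at most $r$ have total mobility of order $r^{1-\alpha}$. Since this is unbounded in $r$, divergences with respect to the Gibbs measure have negligible time integrals.
2. Two explicit vector fields turn the interaction force into $-\nabla\mu(\rho)$ plus a bounded multiple of the error in Widom's insertion formula [24]. They replace the implicit correctors of the non-gradient method [13, Ch. 7].
3. The contribution of that error to the entropy production is quadratic in the deviation of the density.

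### 1.1. The class of admissible kernels and interactions

**Assumption 1.1.** $K$ is completely monotone on $(0,\infty)$ and integrable near $0$. For some $\alpha\in(0,1)$, $t^\alpha K(t)\to c_K\in(0,\infty)$ as $t\to\infty$. Also $\lambda\ge0$, with $\lambda>0$ if $K(0+)<\infty$.

This covers pure power laws and the limiting Rouse kernels of [17] with $p>1$.

**Assumption 1.2.** For each $n$, $H$ is a smooth, symmetric, translation-invariant function of $n$ points of $\mathbb R^d$, and $H(\emptyset)=0$. The insertion energy $e(y|q)=H(q\cup y)-H(q)$ depends only on $y$ and on the points of $q$ at distance less than $1$ from $y$. It satisfies $|e|\le\bar e$ for some constant $\bar e$.

There is no smallness condition on $\bar e$. On a torus of side $L>4$, $H$ is defined by inserting the points one at a time. Examples appear in Section 2.4.

Since $H$ is stable and of finite range, the limit

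$$
f_{\rm ex}(\rho)=-\lim_{\ell\to\infty,\ n/\ell^d\to\rho}\ \ell^{-d}\log\Big(\ell^{-dn}\int_{[0,\ell]^{dn}}e^{-H(q)}dq\Big)
$$

exists, and the free energy $f(\rho)=\rho\log\rho-\rho+f_{\rm ex}(\rho)$ is convex [20, §3.4]. Let $J$ be the one-phase region, namely the set of $\rho>0$ near which $f$ is analytic with $f''>0$. On $J$ put $\mu=f_{\rm ex}'$. The set $J$ contains all small densities (Section 2.4).

Throughout, $U$ is smooth on $\mathbb R\times\mathbb T^d$, has bounded derivatives, and equals $U_0$ for $t\le0$. The initial positions are independent of the noise, and have density proportional to $\exp(-H(q)-\sum_iU_0(q_i/L))$ on $[0,L)^{dN}$. We rescale by

$$
\theta_L=\big(c_K\Gamma(1-\alpha)L^2\big)^{1/\alpha},\qquad x_i(t)=q_i(\theta_Lt)/L .
$$

### 1.2. Summary of Results

An *equilibrium profile* is a continuous $\rho_0:\mathbb T^d\to J$ with mass $\varrho$ such that $f'(\rho_0)+U_0$ is constant. A *regular solution* on $[0,T]$ is a function $\rho\in C^4((-\infty,T]\times\mathbb T^d;J)$ that equals an equilibrium profile for $t\le0$ and satisfies (1.2) with $X(0)\in[0,1)^d$ independent of $B$.

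**Theorem 1.3 (Hydrodynamic limit and tagged particles).** *Under Assumptions 1.1 and 1.2, let $\rho$ be a regular solution on $[0,T]$. As $L\to\infty$, the following hold.*

*(a) For every continuous $g$ on $\mathbb T^d$,*
$$
\sup_{t\le T}\mathbb E\Big|L^{-d}\sum_ig(x_i(t))-\int g\rho_t\Big|\to0 .
$$

*(b) Let $X_i^L$ be the rescaled solution of (1.1) with $H=0$ and with $\Phi$ in place of $U$, using the same initial position and noise as $x_i$. Then*
$$
\sup_{t\le T}\mathbb E|x_1(t)-X_1^L(t)|^2\to0 .
$$

*(c) For fixed $k$, $(x_1,\dots,x_k)$ converges in finite-dimensional distributions to $k$ independent copies of $X$. Moreover $\mathbb E|x_1(t)-x_1(0)|^2\to\mathbb E|X(t)-X(0)|^2$.*

Part (a) implies that regular solutions are unique.

**Theorem 1.4 (Existence of regular solutions).** *Let $H$ satisfy Assumption 1.2.*

*(a) Suppose $U_0$ has an equilibrium profile. Then a regular solution exists on some interval $[0,T_0]$, $T_0>0$. For any $T$, one exists on $[0,T]$ if $U-U_0$ is sufficiently small in $C^{d+7}$.*

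*(b) For every $U$ and $T$ there is $\varrho_*>0$ such that a regular solution exists on $[0,T]$ for all $\varrho<\varrho_*$.*

When $U=0$, the constant $\varrho$ is a regular solution and $X=X(0)+B$. Theorem 1.3(c) then gives the following.

**Corollary 1.5 (The Meta-Theorem at positive density).** *Let $U=0$, $\varrho\in J$, $t>0$ and $\tau=\theta_Lt$. Then*
$$
\lim_{L\to\infty}\frac{\mathbb E|q_1(\tau)-q_1(0)|^2}{\tau^\alpha}=\frac{2d\sin(\pi\alpha)}{\pi\alpha\,c_K},
$$
*which is the value for an isolated particle.*

We do not treat positive mass or phase transitions. The bound on $e$ excludes hard cores, and it admits pair potentials only after saturation at some arbitrarily high local density.

Section 2 collects preliminaries. Sections 3 and 4 concern the macroscopic equation and prove Theorem 1.4. Sections 5–7 prove Theorem 1.3.

## 2. Mathematical Preliminaries

### 2.1. The Volterra form of the GLE

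Hats denote Laplace transforms. The function $\lambda s+s\widehat K(s)$ is a complete Bernstein function tending to infinity. Its reciprocal is therefore a Stieltjes function vanishing at infinity [21, Thm. 7.3]. That is, it equals $\widehat R(s)$ for a completely monotone $R$. Put $R_L(t)=\theta_LL^{-2}R(\theta_Lt)=\int e^{-bt}\nu_L(db)$.

From now on we write $H$ also for $H(Lx)$. Solving the linear part of (1.1) gives

$$
x_i(t)=x_i(0)+B_i^L(t)-\int_0^tR_L(t-s)\big[\nabla_iH(x(s))+\nabla U_s(x_i(s))\big]ds. \tag{2.1}
$$

The coordinates of the $B_i^L$ are independent centered Gaussian processes with covariance $M_L(t)+M_L(t')-M_L(|t-t'|)$, where $M_L(t)=\int_0^tR_L$. Indeed, this function and the covariance of the noise convolved with $R_L$ both have double Laplace transform $(\widehat R_L(s)/s'+\widehat R_L(s')/s)/(s+s')$.

As in [16], we take (2.1) as the meaning of (1.1). The drift is bounded and Lipschitz, so Picard iteration gives a unique jointly measurable solution.

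The choice of $\theta_L$ and the Abelian theorem for Laplace transforms give the first of the limits

$$
\widehat R_L(s)\to s^{-\alpha},\qquad R_L\to\frac{t^{\alpha-1}}{\Gamma(\alpha)}\ \text{ in }L^1(0,T),\qquad m_r:=\nu_L([0,r])\to c_\alpha r^{1-\alpha}, \tag{2.2}
$$

where $c_\alpha>0$. The other two follow from the first by the continuity theorem, the monotonicity of $R_L$, and Scheffé's lemma.

**Lemma 2.1.** *(a) Let $A>0$ and $p\in\{1,\infty\}$. If $y\in L^p(0,T)$ and $0\le y\le y_0+A\,R_L*y$, then $\|y\|_p\le C\|y_0\|_p$, uniformly for large $L$.*

*(b) Consider equations of the form (2.1) whose kernels converge in $L^1(0,T)$ and whose initial values converge in mean square. Suppose their drifts are uniformly bounded, uniformly Lipschitz and uniformly convergent. Then the noises can be coupled so that the solutions converge in mean square, uniformly on $[0,T]$.*

*Proof.* (a) Choose $s_0$ with $A\widehat R_L(s_0)\le1/2$, multiply by $e^{-s_0t}$, and use Young's inequality.

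(b) The covariances converge uniformly, and the noises are equicontinuous in mean square. Coupling their values on a fine grid makes them close in mean square, uniformly in $t$. Now subtract the equations and argue as in (a). ∎

For each $L$ we may approximate $\nu_L$ by a measure with finitely many atoms in $(0,\infty)$. By Lemma 2.1(b), this can be done so accurately that $x_i$ and $X_i^L$ move by at most $1/L$ in mean square and (2.2) still holds. It thus suffices to treat

$$R_L(t)=\sum_k\nu_ke^{-b_kt},$$

a finite sum with $\nu_k,b_k>0$ depending on $L$ and satisfying (2.2). No constant below depends on the number of terms.

### 2.2. A Markovian representation

We use the familiar lift to Ornstein–Uhlenbeck modes [2]. For one particle in a potential $\Phi$, let

$$
du_k=-b_ku_k\,dt-\nu_k\nabla\Phi_t(x)\,dt+\sqrt{2\nu_k}\,dW_k,\qquad dx=\sum_kdu_k. \tag{2.3}
$$

Take $u(0)$ independent of $x(0)$, with law $\gamma=\bigotimes_kN(0,(\nu_k/b_k)I)$. Variation of constants shows that $x$ solves the Volterra equation with kernel $R_L$ and a noise of the required law.

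Write $\gamma$ also for the Gaussian density, and put $D_k=\nabla_x+\nabla_{u_k}$. The generator of (2.3) is

$$
\mathcal L^\Phi=\sum_k\nu_k\,(e^{-\Phi}\gamma)^{-1}D_k\cdot(e^{-\Phi}\gamma\,D_k\,\cdot\,).
$$

For $r\ge1$ define

$$
D^r=\frac1{m_r}\sum_{b_k\le r}\nu_kD_k,\qquad p^r=-D^r\log\gamma=\frac1{m_r}\sum_{b_k\le r}b_ku_k .
$$

Under $\gamma$, each coordinate of $p^r$ has variance at most $r/m_r$. The matrix $D^rp^r$ is constant, with norm at most $r/m_r$. By the Cauchy–Schwarz inequality,

$$
|D^rg|^2\le m_r^{-1}\sum_k\nu_k|D_kg|^2. \tag{2.4}
$$

Note that $D^r-D^1$ contains no derivative in $x$.

### 2.3. Free energy and insertion

In this subsection lengths are microscopic. Let $\Lambda$ be a cube of side $\ell$ and $\omega$ a configuration outside it. Put

$$
z_n=\ell^{-dn}\int_{\Lambda^n}e^{-H(q\cup\omega)+H(\omega)}dq .
$$

The normalized integrand is the *canonical measure*. Its exponent differs from $-H(q)$ by at most $2\bar e\,n_\partial$, where $n_\partial$ counts the points within distance one of $\partial\Lambda$.

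Under the uniform measure, $\mathbb Ee^{cn_\partial}\le\exp(2de^cn/\ell)$. Also $|H|\le\bar en$. Hölder's inequality with exponents $1/(1-\epsilon)$ and $1/\epsilon$ therefore shows that a factor $e^{\pm2\bar en_\partial}$ changes $\log z_n$ by at most $n(C\epsilon+C_\epsilon/\ell)$. Since $|\log z_{n+1}-\log z_n|\le\bar e$, we obtain

$$
\ell^{-d}\log z_n+f_{\rm ex}(n/\ell^d)\to0\qquad(\ell\to\infty). \tag{2.5}
$$

This holds uniformly in $\omega$ and in $n\le M\ell^d$, with or without that factor.

Define Widom's average

$$\sigma_\Lambda=\ell^{-d}\int_\Lambda e^{-e(y|q\cup\omega)}dy\in[e^{-\bar e},e^{\bar e}].$$

Adding one point changes $\log\sigma_\Lambda$ by $O(\ell^{-d})$.

**Lemma 2.2.** *Let $J_0\subset J$ be compact. Under the canonical measure, $\log\sigma_\Lambda+\mu(n/\ell^d)\to0$ in probability as $\ell\to\infty$, uniformly in $\omega$ and $n/\ell^d\in J_0$.*

*Proof.* Let $k=\lfloor\epsilon\ell^d\rfloor$ with $\epsilon$ small. Adding at most $k$ points changes $\sigma_\Lambda$ by a factor $e^{O(\epsilon)}$. Integrating out the last $k$ points one at a time therefore gives

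$$
z_{n+k}=e^{O(\epsilon k)}z_n\,\mathbb E\sigma_\Lambda^k,\qquad z_n\,\mathbb E\sigma_\Lambda^{-k}=e^{O(\epsilon k)}z_{n-k},
$$

with both expectations taken for $n$ particles. By (2.5),

$$\log\mathbb E\sigma_\Lambda^{\pm k}=\mp k\mu(n/\ell^d)+O(\epsilon k)+o(\ell^d).$$

Markov's inequality shows that $|\log\sigma_\Lambda+\mu|\le C\epsilon$ with probability tending to one. ∎

Partition the torus into cubes $\Lambda$ of side $L/\lfloor L/\ell\rfloor$, which we still call $\ell$. Let $x_\Lambda\in\mathbb T^d$ be the rescaled center of $\Lambda$, and let $\ell^d\rho^\Lambda$ be the number of particles in it. We write $o(1)$ for errors that vanish as $L\to\infty$, and $o_\ell(1)$ for errors that vanish as $L\to\infty$ and then $\ell\to\infty$. Both are uniform in $t\le T$.

Given a regular solution $\rho$, define

$$
\mathcal F(y|\rho)=f(y)-f(\rho)-f'(\rho)(y-\rho),\qquad\mathcal F_t=\sum_\Lambda\ell^d\mathcal F\big(\rho^\Lambda|\rho_t(x_\Lambda)\big).
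$$

Fix $\delta>0$ so that the closed $\delta$-neighborhood $J_0$ of the range of $\rho$ lies in $J$. Call $\Lambda$ *good* if $|\rho^\Lambda-\rho_t(x_\Lambda)|\le\delta$. By convexity,

$$
\mathcal F\big(\rho^\Lambda|\rho_t(x_\Lambda)\big)\ge\begin{cases}c\,(\rho^\Lambda-\rho_t(x_\Lambda))^2&\text{if $\Lambda$ is good},\\ c\,(1+\rho^\Lambda)&\text{otherwise}.\end{cases}\tag{2.6}
$$

**Lemma 2.3.** *Suppose $a_t^L\to e^{f'(\rho_t)}$ uniformly. Let $Q_t=Z_t^{-1}e^{-H}\prod_ia_t^L(x_i)\,dx$ be a probability measure on $(\mathbb T^d)^N$. Then*

$$
\log\frac{Z_t}{Z_0}=L^d\int_0^t\!\!\int\rho_s\,\partial_s\mu(\rho_s)\,dx\,ds+No(1),\qquad\log\mathbb E_{Q_t}e^{\mathcal F_t/2}\le No_\ell(1).
$$

*Proof.* Put $\pi(\rho)=\rho f'(\rho)-f(\rho)$, which is nonnegative. Expand $L^{dN}Z_t/N!$ according to the occupation numbers of the cubes. Use

$$\Big|H(q)-\sum_\Lambda H(q\cap\Lambda)\Big|\le2\bar e\sum_\Lambda n_\partial,$$

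and replace $a_t^L$ on $\Lambda$ by $e^{f'(\rho_t(x_\Lambda))}$ at a total cost $e^{o(N)}$. The terms then factor over cubes.

By (2.5) and Stirling's formula, a cube with $n\le M\ell^d$ particles contributes

$$\exp\big(\ell^d[\pi(\rho)-\mathcal F(n/\ell^d|\rho)+o_\ell(1)]\big),\qquad\rho=\rho_t(x_\Lambda).$$

For $n>M\ell^d$, its contribution multiplied by $e^{\ell^d\mathcal F/2}$ is at most $\exp(n[C-\frac12\log M])$. This is at most $e^{-n}$ when $M$ is large. Summing freely over the occupation numbers gives

$$
\log\big(L^{dN}Z_t\,\mathbb E_{Q_t}e^{\mathcal F_t/2}/N!\big)\le L^d\int\pi(\rho_t)+No_\ell(1).
$$

Keeping one term, with total $N$ and occupation numbers within $2$ of $\ell^d\rho_t(x_\Lambda)$, gives the matching lower bound for $\log(L^{dN}Z_t/N!)$. Since $\mathcal F_t\ge0$, these two bounds identify $\log Z_t$ and prove the second claim. The first follows from $\partial_t\pi(\rho)=\partial_t\rho+\rho\,\partial_t\mu(\rho)$ and conservation of mass. ∎

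### 2.4. Examples of admissible interactions

Let $\chi\ge0$ be smooth, with compact support in $\{|y|<1/2\}$.

*Density-dependent energies.* Take $H=\int\Psi(\sum_i\chi(y-q_i))\,dy$, with $\Psi$ smooth and Lipschitz and $\Psi(0)=0$. Convex $\Psi$ gives repulsion. The choice $\Psi(s)=c(1-e^{-s})$ gives a smooth version of the Widom–Rowlinson model.

*Saturated pair potentials.* Suppose $\chi=1$ on $\{|y|\le1/4\}$, and let $V$ be any smooth function supported in that ball. Take

$$H=\sum_{i\ne j}V(q_i-q_j)\,\Psi\Big(\sum_k\chi(q_i-q_k)\Big),$$

where $\Psi$ is smooth, equals $1$ on $[0,M]$ and vanishes beyond $M+1$. A unit ball contains a bounded number of particles with nonzero weight, so $e$ is bounded. This is a pair energy whenever no ball of radius $1/2$ contains more than $M$ points.

For every admissible $H$, the pressure $P(a)=\sup_\rho(\rho\log a-f(\rho))$ is analytic near activity $a=0$. To see this, group the occupied unit cubes into connected clusters. Distinct clusters do not interact, and a cluster of $j$ cubes has weight at most $(\exp(|a|e^{\bar e})-1)^j$. The cluster expansion [14] therefore converges for small $|a|$.

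Also $P(a)\ge ae^{-\bar e}$ for $a>0$. So the density at activity $a$ is $\mathsf n(a)=aP'(a)$, with $P'(0)>0$, and $J$ contains an interval $(0,\rho_*)$. On all of $J$ we let $\mathsf n$ denote the inverse of $e^{f'}$.

## 3. Regularity for a Single Particle

Let $\Phi\in C^4((-\infty,T]\times\mathbb T^d)$ be independent of $t$ for $t\le0$. Start (2.3) with $x(0)$ of density $h_0e^{-\Phi_0}/\varrho$, where $h_0$ is constant. Write the law at time $t$ as $\varrho^{-1}h_te^{-\Phi_t}\gamma\,dx\,du$, and set

$$
\rho_t^L=e^{-\Phi_t}\int h_t\,d\gamma,\qquad v=\sum_k\nu_kD_k\log h .
$$

The forward equation is $\partial_t(he^{-\Phi})=e^{-\Phi}\mathcal L^\Phi h$. Integrating it in $u$ gives

$$
\partial_t\rho^L=\nabla\cdot\int v\,he^{-\Phi}d\gamma. \tag{3.1}
$$

**Lemma 3.1.** *The following hold uniformly for large $L$, $t\le T$ and $r\ge1$.*

*(a) $C^{-1}\le h\le C$ and $|D^r\log h|\le C/m_r$. The field $v$ and its first two $D^r$-derivatives are bounded by $C$.*

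*(b) $\rho^L$ is bounded in $C^2([0,T]\times\mathbb T^d)$. If $\Phi$ comes from a regular solution $\rho$, then $\rho^L\to\rho$ in $C^1$.*

*Proof.* The forward equation reads $\partial_th=\mathcal L^\Phi h+(\partial_t\Phi)h$. As in [11], the Feynman–Kac formula gives

$$
h_t(x,u)=h_0\,\mathbb E\exp\int_0^t(\partial_t\Phi)_{t-s}(Y_s)\,ds. \tag{3.2}
$$

Here $Y$ is the position for (2.3), started at $(x,u)$ with the potential run backwards:

$$
Y_s=x+\sum_k(e^{-b_ks}-1)u_k+\xi_s-\int_0^sR_L(s-s')\nabla\Phi_{t-s'}(Y_{s'})\,ds'.
$$

The Gaussian term $\xi$ does not depend on $(x,u)$. The bounds on $h$ follow at once.

The variation $D_kY$ solves a linear Volterra equation with source $e^{-b_ks}I$. By Lemma 2.1(a), it has norm at most $C$ in $L^\infty(0,T)$ and at most $C/(1+b_k)$ in $L^1(0,T)$.

A second or third variation containing $D_k$ solves the same linear equation. Its source is $R_L$ convolved with products of lower variations, and one factor in each product contains $D_k$. By induction the same two bounds hold. Differentiating (3.2) now gives

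$$
|D_k\log h|+|D_jD_k\log h|+|D_{j'}D_jD_k\log h|\le\frac C{1+b_k}.
$$

Since $\sum_k\nu_k/(1+b_k)=\widehat R_L(1)\le C$, part (a) follows.

For (b), average (3.2) over $u\sim\gamma$. This turns the source of $Y$ into $x+B^L$. The time integral may be extended to $[0,T]$, because $\partial_t\Phi$ vanishes at negative times. Derivatives in $(t,x)$ then fall only on $\Phi$ and on $Y$, and Lemma 2.1(a) bounds them. Finally, $\rho_t^L\to\rho_t$ weakly by Lemma 2.1(b), and the Arzelà–Ascoli theorem upgrades this to convergence in $C^1$. ∎

## 4. Regular Solutions for the Macroscopic Equation

The map $\Phi\mapsto\rho$ gains no derivatives, so we need an estimate that loses none. We prove one for finite sums of exponentials, uniformly in $L$.

Write $\bar\eta=\int\eta\,d\gamma$ and $D=(\sqrt{\nu_k}D_k)_k$. Let $D^*$ be the adjoint of $D$ in $L^2(dx\,d\gamma)$. We use the following spaces, with quotient norms.

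- $\mathcal Y$ consists of restrictions to $t\le T$ of functions in $H^{d+6}(\mathbb R\times\mathbb T^d;L^2(\gamma))$, scalar or vector valued, that vanish for $t<0$.
- $\mathcal Y^+$ is defined in the same way, with an extra half derivative in $t$.
- $\mathcal A$ is the subspace of scalar functions in $\mathcal Y^+$ that do not depend on $u$.

Since $d+6>5+(d+1)/2$, $\mathcal A$ embeds in $C^5$. Young's inequality in Fourier variables shows that $\mathcal A$ is an algebra and multiplies $\mathcal Y$ and $\mathcal Y^+$, with constants independent of $\gamma$. Put $\|\eta\|_{\mathcal X}=\|\eta\|_{\mathcal Y^+}+\|D\eta\|_{\mathcal Y}$.

**Lemma 4.1.** *Let $\psi_0,\kappa\ge c>0$ be smooth on $\mathbb R\times\mathbb T^d$, with bounded derivatives, and let $\mathcal M\eta=\psi_0(\eta-\bar\eta)+\kappa\bar\eta$. The equation*

$$
\partial_t\mathcal M\eta+D^*\psi_0D\eta=\partial_tN_1+D^*N_2 \tag{4.1}
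$$

*has a weak solution, linear in $(N_1,N_2)$, with $\|\eta\|_{\mathcal X}\le C(\|N_1\|_{\mathcal Y^+}+\|N_2\|_{\mathcal Y})$. The constant does not depend on $L$.*

*Proof.* We follow Kaplan [12]. Extend the data to all times and write $\eta=e^{\omega t}\zeta$. Work in the space of $\zeta\in H^{1/2}(\mathbb R;L^2)$ with $D\zeta\in L^2$, and consider the form

$$
\mathfrak a(\zeta,\zeta')=\langle(\partial_t+\omega)\mathcal M\zeta,\zeta'\rangle+\langle\psi_0D\zeta,D\zeta'\rangle .
$$

The operator $\mathcal M$ is self-adjoint and bounded below by $c$. Hence $\mathfrak a(\zeta,\zeta)\ge c'(\omega\|\zeta\|^2+\|D\zeta\|^2)$ for large $\omega$.

Let $\mathsf H$ be the Hilbert transform in $t$, with the sign for which $\langle\partial_t\zeta,\mathsf H\zeta\rangle=\||\partial_t|^{1/2}\zeta\|^2$. The commutator of $|\partial_t|^{1/2}$ and $\mathcal M$ is bounded on $L^2$ by Schur's test, so

$$
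\mathfrak a(\zeta,\mathsf H\zeta)\ge c'\||\partial_t|^{1/2}\zeta\|^2-C(\omega\|\zeta\|^2+\|D\zeta\|^2).
$$

Thus $\mathfrak a(\zeta,(1+\epsilon\mathsf H)\zeta')$ is coercive for small $\epsilon$. Since $1+\epsilon\mathsf H$ is invertible, the Lax–Milgram theorem gives a unique solution and the estimate without derivatives.

A derivative $\partial$ in $t$ or $x$ commutes with $D$ and with averaging over $\gamma$. So $\partial\zeta$ solves an equation of the same form, whose data contain the additional terms $-(\partial\mathcal M)\zeta$ and $-(\partial\psi_0)D\zeta$. Difference quotients and induction give the full estimate. Testing with $\zeta1_{t<0}$ shows that $\zeta$ vanishes for $t<0$. ∎

*Proof of Theorem 1.4.* Write the equilibrium profile as $\rho_0=\mathsf n(a_0e^{-U_0})$. We solve

$$
\partial_t\big(\psi(1+\eta)\big)+D^*\psi D\eta=0,\qquad\psi=\frac{\mathsf n\big(a_0e^{-U}(1+\bar\eta)\big)}{1+\bar\eta}. \tag{4.2}
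$$

*Case (a).* Put $V=U-U_0$, $\psi_0=\rho_0$ and $\kappa=1/f''(\rho_0)$. By analyticity, $\psi$ is a power series in $(\bar\eta,V)$ that begins

$$\psi=\rho_0+(\kappa-\rho_0)\bar\eta-\kappa V+\cdots.$$

Its coefficients are smooth in $x$, and Cauchy's estimates show that their $C^{d+7}$ norms grow at most geometrically. Equation (4.2) is (4.1) with

$$
N_1=\rho_0+\mathcal M\eta-\psi(1+\eta),\qquad N_2=(\rho_0-\psi)D\eta .
$$

Both $N_1-\kappa V$ and $N_2$ are at least quadratic in $(\eta,V)$. If $\|V\|_{\mathcal A}$ is small, Lemma 4.1 gives a contraction on a small ball of $\mathcal X$.

For the short-time statement, cut $V$ off smoothly between $T_0$ and $2T_0$. All derivatives of $V$ vanish at $t=0$, so the result tends to zero in $C^{d+7}$ as $T_0\to0$.

*Case (b).* Divide (4.2) by $a_0$, and put

$$\tilde\psi=\psi/a_0=e^{-U}P'\big(a_0e^{-U}(1+\bar\eta)\big).$$

Let $\psi_0=\kappa$ be the value of $\tilde\psi$ at $\bar\eta=0$. Lemma 4.1 applies uniformly for small $a_0$. Now

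$$
N_1=\psi_0|_{t=0}-\psi_0+(\psi_0-\tilde\psi)(1+\eta),\qquad N_2=(\psi_0-\tilde\psi)D\eta .
$$

On bounded subsets of $\mathcal X$, the map $\eta\mapsto\psi_0-\tilde\psi\in\mathcal A$ has size and Lipschitz constant $O(a_0)$. We obtain a contraction on a large ball once $a_0$ is small. Small values of $a_0$ give all small masses $\varrho$.

*Conclusion.* In both cases $\Phi=\log(a_0/\psi)$ is bounded in $C^5$, uniformly in $L$. The function $h=a_0(1+\eta)$ solves the forward equation of Section 3. By the energy estimate for that linear equation, it coincides with (3.2).

Hence $\rho^L=\psi(1+\bar\eta)$ is $\varrho$ times the density of the particle. It stays in a compact subset of $J$. The definition of $\psi$ says precisely that $\Phi=U+\mu(\rho^L)$. Take a subsequence of $\rho^L$ converging in $C^4$. By Lemma 2.1(b), its limit is a regular solution. ∎

## 5. Local Equilibrium and the Interaction Force

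Fix a regular solution $\rho$, and put $\bar\mu=\mu(\rho_t(x))=\Phi-U$. Lift all $N$ particles as in (2.3), with $\nabla_iH+\nabla U$ in place of $\nabla\Phi$. A subscript $i$ means evaluation at, or differentiation in, $(x_i,u_i)$. Constants $C$ do not depend on $L$, $\ell$ or $r$.

Let $e_i$ be the insertion energy of particle $i$ given the others, so that $\nabla_iH=\nabla e_i$. Let $P_t$ be the law of the lifted system, and let

$$G_t\propto e^{-H-\sum_iU_t(x_i)}\prod_i\gamma(u_i)$$

be the Gibbs measure. Write

$$
\mathcal I(P|Q)=\sum_{i,k}\nu_k\,\mathbb E_P\Big|D_{i,k}\log\frac{dP}{dQ}\Big|^2,\qquad\|Y\|^2=\frac1N\sum_i\mathbb E|Y_i|^2 .
$$

Formula (3.2), applied in dimension $dN$, shows that $g_t=dP_t/dG_t$ satisfies $e^{-CN}\le g_t\le e^{CN}$. For fixed $L$ it also shows that $g_t$ has bounded derivatives in $(x,u)$. This justifies the integrations by parts below.

Since $|\partial_t\log G_t|\le CN$, differentiating the relative entropy $\operatorname{Ent}(P_t|G_t)$ gives

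$$
\int_0^T\mathcal I(P_t|G_t)\,dt\le CN. \tag{5.1}
$$

If $Y$ is a linear function of $u$, then Jensen's inequality and $g_t\le e^{CN}$ give

$$
\|Y(u(t))\|^2\le C\,\mathbb E_\gamma|Y|^2. \tag{5.2}
$$

### 5.1. Divergences are negligible

For a vector field $w_i$, define $\operatorname{div}_i^rw_i=G_t^{-1}D_i^r\cdot(G_tw_i)$ in the sense of distributions.

**Lemma 5.1.** *Suppose that $|w_i|\le A$ and that each $\operatorname{div}_i^rw_i$ is a function of at most linear growth in $u$. Then, for $t\le T$,*

$$
\Big\|\int_0^t\operatorname{div}^rw\,ds\Big\|\le CA/\sqrt{m_r}.
$$

*Proof.* We use the Feynman–Kac bound of [13, App. 1]. Let $Y_i$ be the $i$-th time integral. For $\vartheta\in\mathbb R^N$ put $V=\sum_i\vartheta_i\operatorname{div}_i^rw_i$.

Weight the law of the system at time $s$ by $\exp\int_0^s(V\wedge n)$, and let $y_s$ be the density of this measure with respect to $G_s$. Then $y_0=1$ and

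$$
\frac d{ds}\int y^2dG\le-2\sum_{i,k}\nu_k\int|D_{i,k}y|^2dG+2\int Vy^2dG+CN\int y^2dG .
$$

Integration by parts and (2.4) give

$$
\int Vy^2dG=-2\sum_i\vartheta_i\int y\,w_i\cdot D_i^ry\,dG\le\sum_{i,k}\nu_k\int|D_{i,k}y|^2dG+\frac{A^2|\vartheta|^2}{m_r}\int y^2dG .
$$

Apply Gronwall's inequality and let $n\to\infty$. This yields

$$\mathbb Ee^{\vartheta\cdot Y}\le\exp(CN+TA^2|\vartheta|^2/m_r).$$

Average over $\vartheta\sim N(0,\tau I)$ with $\tau=m_r/(4TA^2)$ to get $\mathbb Ee^{\tau|Y|^2/2}\le e^{CN}$. Jensen's inequality finishes the proof. ∎

### 5.2. Replacement of the force

Let $\sigma_i$ be Widom's average for the cube containing particle $i$, computed with that particle removed. Put

$$
\varphi_i=e^{-\bar\mu(x_i)}/\sigma_i-1 .
$$

This is a bounded function of the positions alone. For a one-particle field $v(t,x,u)$ define

$$
\beta^r=D^r\cdot v-(\nabla\Phi+p^r)\cdot v .
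$$

**Lemma 5.2.** *Suppose that $v$ and its first two $D^r$-derivatives are bounded by $C$. Then*

$$
(\nabla\bar\mu(x_i)-\nabla e_i)\cdot v_i=\varphi_i\beta_i^r+\varepsilon_i+\varepsilon_i', \tag{5.3}
$$

*where, for fixed $\ell$ and $r$, and uniformly over such $v$,*

$$
\Big\|\int_0^t\varepsilon\,ds\Big\|\le\frac C{\sqrt{m_r}}+o(1),\qquad|\varepsilon_i'|\le C|p_i^r|\,1\{|p_i^r|>\sqrt L\}.
$$

*Proof.* We have $\operatorname{div}_i^rw=D_i^r\cdot w-(\nabla e_i+\nabla U+p_i^r)\cdot w$. Consequently

$$
\operatorname{div}_i^rv_i=\beta_i^r+(\nabla\bar\mu-\nabla e_i)\cdot v_i,\qquad\operatorname{div}_i^r(e^{e_i-\bar\mu}v_i)=e^{e_i-\bar\mu}\beta_i^r .
$$

Subtracting gives

$$
(\nabla\bar\mu-\nabla e_i)\cdot v_i=\operatorname{div}_i^r\big[(1-e^{e_i-\bar\mu})v_i\big]+\varphi_i\beta_i^r+(e^{e_i}-1/\sigma_i)\,e^{-\bar\mu}\beta_i^r .
$$

The field in brackets is bounded, so Lemma 5.1 controls the first term by $C/\sqrt{m_r}$.

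In the last term, cut off $p^r$ smoothly between $|p^r|=\sqrt L$ and $|p^r|=2\sqrt L$. The error is $\varepsilon_i'$. Let $\Theta$ denote $e^{-\bar\mu}\beta^r$ after this cutoff. Then $|\Theta|+|D^r\Theta|\le C_r\sqrt L$.

With the other particles fixed, the function $k_0=1-e^{-e_i}/\sigma_i$ of $x_i$ is bounded and has mean zero on each cube. On a given cube, let $k_j$ be its average over the first $j$ coordinates, so that $k_d=0$. Let $\xi_j$ be the primitive of $k_{j-1}-k_j$ in the $j$-th coordinate, starting from the lower face.

Then $\xi_j$ vanishes on both faces normal to that coordinate. Hence $\nabla\cdot\xi=k_0$ on the whole torus. The cubes have macroscopic side $\ell/L$, so $|\xi|\le C\ell/L$. We compute

$$
\operatorname{div}_i^r(e^{e_i}\Theta_i\xi)=(e^{e_i}-1/\sigma_i)\Theta_i+e^{e_i}\xi\cdot\big(D^r\Theta_i-(\nabla U+p_i^r)\Theta_i\big).
$$

By Lemma 5.1, the time integral of the left side has norm at most $C_{r,\ell}L^{-1/2}$. By (5.2), so does the time integral of the last term. This proves (5.3). ∎

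### 5.3. The one-block estimate

The next lemma follows the scheme of [8].

**Lemma 5.3.** *We have*

$$
\int_0^T\mathbb E\sum_{\Lambda\text{ good}}\ell^d\,\big|\log\sigma_\Lambda+\mu(\rho^\Lambda)\big|\,dt=No_\ell(1).
$$

*Proof.* Let $\bar g$ be the average of $g_t$ over all the modes. Gaussian integration by parts shows that $\nabla_i\bar g$ is the corresponding average of $D_i^1g-p_i^1g$. By the Cauchy–Schwarz inequality, (2.4), (5.1) and (5.2),

$$
\int_0^T\sum_i\int|\nabla_i\sqrt{\bar g}|^2dG_t\,dt\le CN. \tag{5.4}
$$

Fix $\epsilon>0$. Let $\Omega_\Lambda$ be the event that $\Lambda$ is good and $|\log\sigma_\Lambda+\mu(\rho^\Lambda)|>\epsilon$. Condition $G_t$ on the set of labels in $\Lambda$ and on the other positions.

If $\Lambda$ is good, it contains at most $C\ell^d$ particles. The conditional density relative to the uniform measure then lies between $C_\ell^{-1}$ and $C_\ell$. The conditional measure therefore satisfies a Poincaré inequality with constant $C_\ell'L^{-2}$.

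For large $L$, this measure is also at most twice the canonical measure. By Lemma 2.2 it gives $\Omega_\Lambda$ probability $o_\ell(1)$. Splitting $\sqrt{\bar g}$ into its conditional mean and its fluctuation gives

$$
P_t(\Omega_\Lambda)\le o_\ell(1)+2C_\ell'L^{-2}\int\sum_{i:\,x_i\in\Lambda}|\nabla_i\sqrt{\bar g}|^2dG_t .
$$

Sum over cubes, integrate in time, and use (5.4). The quantity $|\log\sigma_\Lambda+\mu(\rho^\Lambda)|$ is bounded on good cubes, and $\epsilon$ is arbitrary. The lemma follows. ∎

## 6. The Relative Entropy Estimate

Let $h$, $v$ and $\rho^L$ be as in Section 3, for $\Phi=U+\bar\mu$. We compare $P_t$ with

$$
Q_t=Z_t^{-1}e^{-H}\prod_i\big(h_te^{-U_t}\gamma\big)(x_i,u_i).
$$

Then $Q_0=P_0$. The position marginal of $Q_t$ has the form in Lemma 2.3, with $a^L=\rho^Le^{\bar\mu}\to e^{f'(\rho)}$. Put $S(t)=\operatorname{Ent}(P_t|Q_t)$.

We repeatedly use the entropy inequality $\mathbb E_{P_t}\Psi\le S(t)+\log\mathbb E_{Q_t}e^\Psi$. Together with Lemma 2.3, it gives

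$$
\mathbb E\mathcal F_t\le2S(t)+No_\ell(1). \tag{6.1}
$$

**Theorem 6.1.** *We have $\sup_{t\le T}S(t)=No(1)$ and $\int_0^T\|\varphi\|^2dt=o_\ell(1)$.*

*Proof.* The part of the generator acting on particle $i$ is

$$\mathcal L_i=\mathcal L^\Phi+(\nabla\bar\mu-\nabla e_i)\cdot\sum_k\nu_kD_k.$$

Differentiating $S$ gives Yau's identity

$$
S'+\mathcal I(P_t|Q_t)=\mathbb E\sum_i\Big[\frac{\mathcal L_ih_i-\partial_th_i}{h_i}+\partial_tU(x_i)\Big]+\partial_t\log Z_t .
$$

Since $\partial_th=\mathcal L^\Phi h+(\partial_t\Phi)h$, the bracket equals $(\nabla\bar\mu-\nabla e_i)\cdot v_i-\partial_t\bar\mu(x_i)$. Set

$$
\hat\beta^r=\beta^r+v\cdot D^r\log h=(he^{-\Phi}\gamma)^{-1}D^r\cdot(he^{-\Phi}\gamma\,v).
$$

Lemma 3.1 gives $|\hat\beta^r-\beta^r|\le C/m_r$ and allows us to apply Lemma 5.2. By (5.2), $\mathbb E\sum_i|\varepsilon_i'|\le C_rNL^{-1/2}$. Using also Lemma 2.3, we obtain

$$
\begin{aligned}
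S(t)+\int_0^t\mathcal I(P_s|Q_s)\,ds\le{}&\int_0^t\Big\{\mathbb E\sum_i\big[\varphi_i\hat\beta_i^r-\partial_s\bar\mu(x_i)\big]+L^d\!\int\rho\,\partial_s\bar\mu\Big\}ds\\
&+N\big(Cm_r^{-1/2}+o(1)\big).
\end{aligned}\tag{6.2}
$$

*Step 1: removing the dependence on $r$.* The operator $D_i^r-D_i^1$ does not act on the positions, and hence does not act on $\varphi_i$. Integration by parts and (2.4) give

$$
\begin{aligned}
\mathbb E\sum_i\varphi_i(\hat\beta_i^r-\hat\beta_i^1)&=-\mathbb E\sum_i\varphi_i\,v_i\cdot(D_i^r-D_i^1)\log\frac{dP_s}{dQ_s}\\
&\le\mathcal I(P_s|Q_s)+C\,\mathbb E\sum_i\varphi_i^2 .
\end{aligned}\tag{6.3}
$$

*Step 2: averaging over the modes.* Under $Q_s$, given the positions, the $u_i$ are independent with densities proportional to $h(x_i,\cdot)\gamma$. By (3.1), the conditional mean of $\hat\beta_i^1$ is $\partial_s\log\rho^L(x_i)$.

Since $|\hat\beta^1|\le C(1+|p^1|)$ and $h$ is bounded above and below, $\hat\beta_i^1$ is conditionally sub-Gaussian with a uniform constant. For large $C$, the variable

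$$\Psi=\sum_i\varphi_i\big(\hat\beta_i^1-\partial_s\log\rho^L(x_i)\big)-C\sum_i\varphi_i^2$$

therefore satisfies $\mathbb E_{Q_s}e^\Psi\le1$. The entropy inequality and Lemma 3.1(b) yield

$$
\mathbb E\sum_i\varphi_i\hat\beta_i^1\le S(s)+\mathbb E\sum_i\big[\varphi_i\,\partial_s\log\rho(x_i)+C\varphi_i^2\big]+No(1). \tag{6.4}
$$

*Step 3: cancellation of the linear terms.* It remains to bound

$$
\Xi_s=\sum_i\big[\varphi_i\,\partial_s\log\rho(x_i)-\partial_s\bar\mu(x_i)+C\varphi_i^2\big]+L^d\int\rho\,\partial_s\bar\mu .
$$

Split this over cubes, and evaluate the smooth functions at $x_\Lambda$, at cost $No(1)$. A cube that is not good contributes at most $C\ell^d(1+\rho^\Lambda)$.

On a good cube, write $\rho=\rho_s(x_\Lambda)$. Up to errors whose total time integral has expectation $No_\ell(1)$, Lemma 5.3 lets us replace $\varphi_i$ by

$$
e^{\mu(\rho^\Lambda)-\mu(\rho)}-1=\mu'(\rho)(\rho^\Lambda-\rho)+O\big((\rho^\Lambda-\rho)^2\big).
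$$

Since $\partial_s\bar\mu=\mu'(\rho)\partial_s\rho$, the cube then contributes

$$
\ell^d\mu'(\rho)\,\partial_s\rho\;(\rho^\Lambda-\rho)\Big(\frac{\rho^\Lambda}\rho-1\Big)+\ell^dO\big((\rho^\Lambda-\rho)^2\big)=\ell^dO\big((\rho^\Lambda-\rho)^2\big).
$$

The same bounds apply to $\sum_i\varphi_i^2$ alone. By (2.6) and (6.1),

$$
\int_0^t\mathbb E\Big[|\Xi_s|+\sum_i\varphi_i^2\Big]ds\le C\int_0^tS(s)\,ds+No_\ell(1). \tag{6.5}
$$

Insert (6.3)–(6.5) into (6.2). The terms $\mathcal I$ cancel, leaving

$$
S(t)\le C\int_0^tS(s)\,ds+N\big(Cm_r^{-1/2}+o_\ell(1)\big).
$$

Apply Gronwall's inequality. Let $L\to\infty$, then $\ell\to\infty$, and then $r\to\infty$, using (2.2). This proves the first claim, and (6.5) gives the second. ∎

*Proof of Theorem 1.3(a).* By (6.1) and Theorem 6.1, $\mathbb E\mathcal F_t=No_\ell(1)$. Then (2.6) gives

$$\mathbb E\sum_\Lambda\ell^d|\rho^\Lambda-\rho_t(x_\Lambda)|=No_\ell(1),$$

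which implies the assertion. ∎

## 7. Asymptotic Analysis of the Paths and the Mean-Squared Displacement

Let $\mathcal E_i(s)=\nabla_iH(x(s))-\nabla\bar\mu_s(x_i(s))$ be the difference between the true interaction force and the macroscopic one.

**Proposition 7.1.** *As $L\to\infty$, we have $\|\int_0^tc(s)\mathcal E(s)\,ds\|\to0$, uniformly over $t\le T$ and deterministic measurable $c$ with $|c|\le1$.*

*Proof.* Apply Lemma 5.2 with $v$ equal to $c(s)$ times a coordinate vector. Then $|\beta^r|\le C(1+|p^r|)$. For $M\le\sqrt L$, put

$$\tau_M=\sup_{s\le T}\big\|p^r1\{|p^r|>M\}\big\|.$$

We obtain

$$
\Big\|\int_0^tc\,\mathcal E\,ds\Big\|\le\frac C{\sqrt{m_r}}+C(1+M)\int_0^T\|\varphi\|\,ds+C\tau_M+o(1).
$$

For a small $c_r>0$, the entropy inequality and conditional independence under $Q_s$ give

$$
c_r\tau_M^2\le\sup_s\frac{S(s)}N+C\,\mathbb E_\gamma\big[e^{c_r|p^r|^2};\,|p^r|>M\big].
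$$

The last term tends to zero as $M\to\infty$, uniformly for large $L$. Now use Theorem 6.1, and let $L$, $\ell$, $M$ and $r$ tend to infinity in that order. ∎

*Proof of Theorem 1.3(b) and (c).* Subtracting the two Volterra equations gives

$$
x_i-X_i^L=-R_L*\mathcal E_i-R_L*\big[\nabla\Phi(x_i)-\nabla\Phi(X_i^L)\big].
$$

By Lemma 2.1(a) and exchangeability, (b) follows once we show that $\sup_t\|R_L*\mathcal E(t)\|\to0$.

Split $R_L=R^\le+R^>$ according to whether $b_k\le r$. Since $0\le R^\le\le m_r$, Proposition 7.1 gives $\sup_t\|R^\le*\mathcal E(t)\|\to0$ for fixed $r$.

For the fast part, let $u_i^>=\sum_{b_k>r}u_{i,k}$. Let $\tilde u_i^>$ be the same sum for the stationary Ornstein–Uhlenbeck modes obtained by deleting the force from (2.3). Variation of constants gives

$$
R^>*\mathcal E_i=\tilde u_i^>-u_i^>-R^>*\nabla\Phi(x_i).
$$

Both $\int_0^\infty R^>$ and the variance under $\gamma$ of a coordinate of $u^>$ equal

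$$\sum_{b_k>r}\nu_k/b_k\le2\widehat R_L(r).$$

By (5.2) and (2.2),

$$
\limsup_{L\to\infty}\ \sup_{t\le T}\|R^>*\mathcal E(t)\|\le Cr^{-\alpha/2}.
$$

Letting $r\to\infty$ proves (b).

By (a) at $t=0$ and exchangeability, $x_1(0),\dots,x_k(0)$ converge in law to independent points with density $\rho_0/\varrho$ [22, Prop. I.2.2]. These variables are bounded, so they can be coupled to converge in mean square. The noises of different particles are independent.

Lemma 2.1(b) now couples $X_1^L,\dots,X_k^L$ so that they converge in mean square to independent copies of $X$. Together with (b), this proves (c). ∎

*Proof of Corollary 1.5.* By Theorem 1.3(c), $L^{-2}\mathbb E|q_1(\tau)-q_1(0)|^2\to2d\,t^\alpha/\Gamma(1+\alpha)$. Substitute $\tau^\alpha=c_K\Gamma(1-\alpha)L^2t^\alpha$ and use $\Gamma(1-\alpha)\Gamma(1+\alpha)=\pi\alpha/\sin(\pi\alpha)$. ∎
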